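# Varieties of maximal Albanese dimension with $\chi(\omega_X)<0$ in every positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct smooth minimal threefolds of general type in characteristic $p$ with maximal Albanese dimension, ordinary Albanese variety, and $\chi(\omega_X)<0$. Thus the Green–Lazarsfeld inequality fails in positive characteristic, and Miyaoka's inequality $K_X\cdot c_2(X)\ge0$ fails even for non-uniruled threefolds. This answers a question of Baudin and a question of Patakfalvi, Schwede and Tucker. In dimension at least four we also give examples whose Albanese map is finite and separable.

## 1. Introduction

### Known results

A smooth projective variety $X$ has *maximal Albanese dimension* if its Albanese map is generically finite onto its image. Over $\mathbb C$, Green and Lazarsfeld [GL] proved that such a variety satisfies
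$$\chi(X,\omega_X)\ge 0. \tag{GL}$$

In characteristic $p$, the sheaf-theoretic generic vanishing theorem fails, by Hacon–Kovács [HK] and Filipazzi [F], although a Frobenius version survives [HP]. The numerical statement (GL) remained open. The best result is due to Baudin [B], who proved (GL) when Frobenius acts bijectively on every $H^i(X,\mathcal O_X)$. He asks in [B, §1.1]:

> Does there exist a smooth projective threefold $X$ of maximal Albanese dimension in positive characteristic for which $\chi(X,\omega_X)<0$? Can this happen when $\operatorname{Alb}(X)$ is ordinary?

A second question concerns minimal threefolds. For a smooth threefold, $24\chi(\omega_X)=K_X\cdot c_2(X)$. Over $\mathbb C$, Miyaoka's inequality [M] gives $\chi(\omega_X)>0$ for every Gorenstein minimal threefold of general type. Patakfalvi, Schwede and Tucker ask whether this holds in characteristic $p$ [PST, Question 5.33]. (The question is printed with $\mathcal O_X$ in place of $\omega_X$; the characteristic-zero theorem it refers to is the one just stated.) The analogue for surfaces is true, by Gu–Sun–Zhou [GSZ]. For threefolds, a weaker inequality of Miyaoka–Yau type is due to Zhang [Z].

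### New results

We work over $k=\overline{\mathbb F}_p$, for an arbitrary prime $p$. Base change gives examples over every algebraically closed field of characteristic $p$.

**Theorem A.** *There are smooth projective threefolds $X$ such that*

1. *$K_X$ is nef and big;*
2. *$X$ has maximal Albanese dimension and $\operatorname{Alb}(X)$ is ordinary;*
3. *$\chi(\omega_X)<0$, or equivalently $K_X\cdot c_2(X)<0$.*

*Moreover, $\chi(\omega_X)$ can be made arbitrarily negative with $\operatorname{Alb}(X)$ in a fixed isogeny class.*

This settles both questions. Products with ordinary curves of genus at least $2$ give minimal counterexamples to (GL), with ordinary Albanese variety, in every dimension at least $3$.

**Theorem B.** *Let $C_1,C_2,C_3$ be any smooth projective curves. There are smooth projective threefolds $X$, with a generically finite purely inseparable morphism $X\to C_1\times C_2\times C_3$ of degree $p^2$, for which $\chi(\omega_X)$ is arbitrarily negative.*

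**Theorem C.** *Let $T$ be a smooth projective curve of genus at least $2$, and let $n\ge4$. There is a smooth projective $n$-fold $X$ with a finite separable morphism $X\to T^n$ and $\chi(\omega_X)<0$.*

Section 6 shows that dimension three is the smallest possible, and that the Albanese map in Theorem A is necessarily inseparable.

### Method

Budur and Wang [BW] disproved the signed Euler characteristic conjecture for very affine varieties. They placed a product of curves in a torus and divided the torus by a finite cyclic group of translations. The image has many singular points, each contributing with the wrong sign.

Like them, we use singularities to get the wrong sign. Our construction has a similar description in terms of the infinitesimal translation group $\mu_q$, where $q$ is a power of $p$. Given rational functions $\varphi_a$ on $C_a$, consider the three curves $\psi_a^q=\varphi_a$ in $C_a\times\mathbb G_m$. We take the image of their product in
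$$C_1\times C_2\times C_3\times(\mathbb G_m^3/\mu_q),$$
where $\mu_q$ is embedded diagonally. For suitable $\varphi_a$, resolving the singularities changes the coherent Euler characteristic by enough to give it the wrong sign.

Our choice of the $\varphi_a$ is related to Hirokado's vector field $\sum(y_a^p-y_a)\partial/\partial y_a$ [H]. Theorem C uses a separate argument, combining the Kodaira–Parshin construction with Szpiro's Frobenius base change trick.

## 2. The construction

Fix the following data, where $a=1,2,3$:

- a power $q>1$ of $p$, and integers $b_a$ prime to $p$;
- smooth projective curves $C_a$ of genus $g_a$;
- separable, tamely ramified maps $y_a:C_a\to\mathbb P^1$ of degree $d_a$, unramified over $\infty$.

Put $d=d_1d_2d_3$. Let $Q>2$ be a power of $p$ such that $q\mid Q$ and all branch points lie in $\mathbb F_Q$. There are arbitrarily large such $Q$. Put
$$m=Q-1,\qquad \varphi_a=(1-y_a^{-m})^{b_a},\qquad S_a=y_a^{-1}(\infty),\qquad Z_a=y_a^{-1}(\mathbb F_Q)_{\rm red}.$$
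Choose $\lambda_a\in k$ with $\lambda_a^mb_a=1$, taking $\lambda_a=1$ if $p=2$, and set $z_a=\lambda_ay_a$. Since $m\equiv-1\pmod q$, we have:

**(F1)** The divisor of $\varphi_a$ is supported on $Z_a$. At a point of $Z_a$ with ramification index $\varepsilon$, the order of $\varphi_a$ is congruent to $\varepsilon b_a$ modulo $q$. In particular it is prime to $p$.

**(F2)** The form $d\varphi_a/\varphi_a=-b_a\,dy_a/(y_a^Q-y_a)$ has divisor $(m-1)S_a-Z_a$.

**(F3)** At a point of $S_a$ we have $\varphi_a=1-t_a^m$, for a formal parameter $t_a$ that agrees with $1/z_a$ to first order.

Let $P=C_1\times C_2\times C_3$ and
$$L=k(P)(\xi,\eta),\qquad \xi^q=\varphi_1/\varphi_2,\qquad \eta^q=\varphi_3/\varphi_2 .$$
This extension has degree $q^2$, because $d(\varphi_1/\varphi_2)\wedge d(\varphi_3/\varphi_2)\neq0$. It contains every $(\varphi_a/\varphi_c)^{1/q}$, so the construction is symmetric in the three indices.

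Call the $d$ points of $S_1\times S_2\times S_3$ *triple points*. Call the curves $\{s_1\}\times\{s_2\}\times C_3$ with $s_a\in S_a$, and their analogues in the other two directions, *double lines*.

Let $W_0\to P$ be the blow-up of the triple points, with exceptional divisor $E$. Let $W\to W_0$ be the blow-up of the strict transforms of the double lines, which are disjoint. Its exceptional divisor is $F=F_{12}+F_{13}+F_{23}$, where $F_{12}$ lies over $S_1\times S_2\times C_3$, and so on. We suppress pullbacks of divisors from the notation.

Let $\pi:Y\to W$ be the normalization of $W$ in $L$. It is a finite homeomorphism.

We say that $Y$ has *type* $\frac1q(w_1,w_2,w_3)$ at a point if, for suitable formal coordinates $x_1,x_2,x_3$ on $W$, its completed local ring is
$$k[[x_1^{1/q},x_2^{1/q},x_3^{1/q}]]^{\mu_q},$$
where $\mu_q$ acts with weights $w_1,w_2,w_3$. These are toric singularities.

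**Lemma 2.1.** *The variety $Y$ is smooth except over the following disjoint loci.*

*(i) The points of $Z_1\times Z_2\times Z_3$. The type is $\frac1q(\nu_1^{-1},\nu_2^{-1},\nu_3^{-1})$, where $\nu_a$ is the order of $\varphi_a$ and inverses are taken modulo $q$.*

*(ii) The curves $\Gamma\subset F_{ac}$ defined by $z_a/z_c=\zeta$, where $\zeta^m=1$. The type is $\frac1q(1,1,0)$, with $\Gamma=\{x_1=x_2=0\}$.*

*(iii) The points of $E$ at which $z_1/z_3$ and $z_2/z_3$ are $m$-th roots of unity. The type is $\frac1q(1,1,1)$.*

*Proof.* Normalization commutes with completion. Let $R$ be the completed local ring of $W$ at a closed point, and write $\langle f,g\rangle$ for the field $\operatorname{Frac}(R)(f^{1/q},g^{1/q})$. For coordinates $x_1,x_2,x_3$ of $R$, there are three normal forms:

| Field | Normalization of $R$ |
|---|---|
| $\langle x_1,x_3\rangle$ | regular |
| $\langle x_1/x_2,\ x_3\rangle$ | type $\frac1q(1,1,0)$ |
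| $\langle x_1^{\nu_1}/x_2^{\nu_2},\ x_3^{\nu_3}/x_2^{\nu_2}\rangle$, with $p\nmid\nu_a$ | type $\frac1q(\nu_1^{-1},\nu_2^{-1},\nu_3^{-1})$ |

Each line follows by intersecting the field with $k[[x_1^{1/q},x_2^{1/q},x_3^{1/q}]]$.

Let $(c_1,c_2,c_3)\in P$ be the image of our point. If $c_a\in Z_a$ for all $a$, write $\varphi_a=x_a^{\nu_a}$. This gives (i).

Otherwise, by symmetry, assume that $c_2\notin Z_2$, and that $c_2\in S_2$ if some $c_a$ lies in $S_a$. For $a\ne2$ with $c_a\notin S_a$, define $x_a$ as follows. If $c_a\in Z_a$, it is a $\nu_a$-th root of $\varphi_a/\varphi_2$. If not, it is $\varphi_a/\varphi_2$ minus its value at the point. By (F1) and (F2), $x_a$ can replace the local parameter of $C_a$ in a coordinate system. Also $x_a^{1/q}$ generates the same extension as $(\varphi_a/\varphi_2)^{1/q}$. So if at most one $c_a$ lies in $S_a$, we have the first normal form.

*Over a double line, away from the triple points.* Say $c_1\in S_1$ and $c_2\in S_2$. Multiply the parameters in (F3) by $\varphi_2^{-1/m}$, so that $\varphi_1/\varphi_2-1=t_2^m-t_1^m$. By symmetry it suffices to use the chart $t_1=xw$, $t_2=x$. Since $m\equiv-1\pmod q$, the field is
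$$\langle (1-w^m)/x,\ x_3\rangle .$$
At a point with $x=0$, this is the first normal form if $w^m\neq1$, and the second if $w^m=1$.

*Over a triple point.* After the same rescaling, the field is generated by the $q$-th roots of the differences $t_a^m-t_c^m$. By symmetry it suffices to use the chart
$$t_1=exw,\qquad t_2=ex,\qquad t_3=e, \tag{1}$$
in which $E=\{e=0\}$ and $F_{12}=\{x=0\}$. The field is $\langle U,V\rangle$, where
$$U=\frac{1-w^m}{ex},\qquad V=\frac{1-x^m}{e},\qquad \frac VU=\frac{x-x^Q}{1-w^m}.$$
Consider a point with $e=0$.

- Suppose $w^m\ne1$. Then $V/U$ minus its value can replace the coordinate in the $x$-direction. One of $1/U$ and $1/V$ is $e$ times a unit. We get the first normal form.
- Suppose $w^m=1$ and $x^m\ne1$. Put $s=(1-w^m)/(1-x^m)$. The field is $\langle s/x,1/V\rangle$. This is the first normal form if $x\neq0$, and the second if $x=0$.
- Suppose $w^m=x^m=1$. The coordinates $(1-w^m)/x,\ e,\ 1-x^m$ give the third normal form with all $\nu_a=1$. ∎

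Blowing up the reduced curves over (ii) resolves those singularities. Each remaining singularity is isolated and has a projective toric resolution, given by blowing up an ideal primary to the maximal ideal. Such an ideal descends from the completion. We thus obtain a smooth projective threefold $X$ with a birational morphism $X\to Y$.

Toric resolutions have no higher direct images of the structure sheaf, in any characteristic [KKMS, Ch. I, §3]. Hence
$$\chi(\omega_X)=-\chi(\mathcal O_X)=-\chi(\mathcal O_Y). \tag{2}$$

## 3. The Euler characteristic

Let $\{x\}$ denote the fractional part of $x$. Define
$$n_l=\lfloor lm/q\rfloor,\qquad N_{a,j}=\mathcal O_{C_a}\big(\lfloor \tfrac jq\operatorname{div}\varphi_a\rfloor\big),$$
$$\chi_{a,j}=\chi(N_{a,j})=1-g_a-\sum_{z\in Z_a}\Big\{\frac{j\operatorname{ord}_z\varphi_a}{q}\Big\}.$$
In all sums below, the indices $i,j,j_a$ run from $0$ to $q-1$.

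**Proposition 3.1.** *We have*
$$
\begin{aligned}
\chi(\mathcal O_X)={}&\sum_{q\mid j_1+j_2+j_3}\chi_{1,j_1}\chi_{2,j_2}\chi_{3,j_3}\;+\;d\sum_{i,j}\binom{n_{i+j}}3\\
&-\sum_{a=1}^3\frac d{d_a}\sum_{i,j}\sum_{r=1}^{n_i}(r-1)\big(\chi_{a,j}+d_a(n_{i+j}-r)\big).
\end{aligned}\tag{3}
$$

*Proof.* Let $\mathcal A_P,\mathcal A_{W_0},\mathcal A_W$ be the integral closures of the respective structure sheaves in $L$. By (2), we must compute $\chi(\mathcal A_W)$. These sheaves are reflexive, so equality with a locally free subsheaf of $L$ can be checked in codimension one.

We use the following elementary fact.

> $(*)$ Let $\operatorname{val}$ be a normalized discrete valuation of $k(P)$, extended to $L$. Suppose $\operatorname{val}(\alpha)=\nu/q$ with $p\nmid \nu$. Suppose $\beta$ is a unit whose residue has degree $q$ over the residue field of the valuation on $k(P)$. Consider the elements $\alpha^l\beta^j$, where $0\le j<q$ and, for each $j$, the exponent $l$ runs through a complete residue system modulo $q$. They form a basis of $L$, and a linear combination of them is integral if and only if each term is.

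Indeed, terms with different $l$ modulo $q$ have different valuations modulo $\mathbb Z$. Terms with the same $l$ modulo $q$ cannot cancel to leading order, because the residues of the $\beta^j$ are independent.

**Step 1: the sheaf on $P$.** We claim that
$$\mathcal A_P=\bigoplus_{i,j}\xi^i\eta^j\,\big(N_{1,i}\boxtimes N_{2,-i-j}\boxtimes N_{3,j}\big). \tag{4}$$
The right side is symmetric in the three indices. Along a component of $Z_1$, apply $(*)$ with $\alpha=\xi$ and $\beta=\eta$. Symmetry handles $Z_2$ and $Z_3$.

At a general point of any other prime divisor, the $\varphi_a$ are units and at most one $d\varphi_a$ vanishes. So $d(\varphi_1/\varphi_2)\wedge d(\varphi_3/\varphi_2)\ne0$ there, and $\mathcal O_P[\xi,\eta]$ is regular. This proves (4). By the Künneth formula, $\chi(\mathcal A_P)$ is the first term of (3).

**Step 2: the triple points.** Put $u=\xi-1$ and $v=\eta-1$. Near a triple point, the $u^iv^j$ form a basis of $\mathcal A_P$. Along $E$, both $u$ and $v$ have valuation $m/q$. The function $(v/u)^q$ restricts on $E$ to
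$$(t_2^m-t_3^m)/(t_2^m-t_1^m),$$
which has simple zeros and so is not a $p$-th power. Applying $(*)$ with $\alpha=u$ and $\beta=v/u$ gives
$$\mathcal A_{W_0}=\bigoplus_{i,j}u^iv^j\,\mathcal O(n_{i+j}E)\quad\text{near }E. \tag{5}$$
Pulling back a vector bundle under a blow-up with smooth centre preserves $\chi$. Also
$$\sum_{r=1}^n\chi(\mathcal O_{\mathbb P^2}(-r))=\binom n3 .$$
Hence $\chi(\mathcal A_{W_0})-\chi(\mathcal A_P)$ is the second term of (3).

**Step 3: the double lines.** Take $\ell=\{s_1\}\times\{s_2\}\times C_3$. By (4) and (5), near its strict transform we have
$$\mathcal A_{W_0}=\bigoplus_i u^i\mathcal B_i,$$
with $\mathcal B_i\subset k(P)(\eta)$ locally free. Explicitly, $\mathcal B_i=\bigoplus_j\eta^jN_{3,j}$ away from $E$, and $\mathcal B_i=\bigoplus_jv^j\mathcal O(n_{i+j}E)$ near $E$.

Filter $\mathcal B_i$ by degree in $\eta$, which is the same as degree in $v$. The graded pieces are the line bundles $N_{3,j}(n_{i+j}E)$.

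Let $F_\ell$ be the component of $F$ over $\ell$. Along it, $u$ has valuation $m/q$, and $\eta^q$ restricts to $\varphi_3$, which is not a $p$-th power. Applying $(*)$ with $\alpha=u$ and $\beta=\eta$ gives
$$\mathcal A_W=\bigoplus_iu^i\mathcal B_i(n_iF_\ell)\quad\text{near }F_\ell. \tag{6}$$

The strict transform of $\ell$ has normal bundle $\mathcal O_{C_3}(-S_3)^{\oplus2}$. Therefore $F_\ell\cong\mathbb P^1\times C_3$, and
$$\mathcal O(F_\ell)|_{F_\ell}=\mathcal O(-1)\boxtimes\mathcal O(-S_3),\qquad \mathcal O(E)|_{F_\ell}=\mathcal O\boxtimes\mathcal O(S_3).$$
The quotient of (6) by the pullback of $\mathcal A_{W_0}$ has a filtration with pieces
$$N_{3,j}(n_{i+j}E+rF_\ell)|_{F_\ell},\qquad 1\le r\le n_i.$$
Such a piece has Euler characteristic $(1-r)\big(\chi_{3,j}+d_3(n_{i+j}-r)\big)$. There are $d/d_3$ double lines in this direction. Summing over the three directions gives the last term of (3). ∎

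**Examples.** Take all $b_a=1$.

- For $C_a=\mathbb P^1$, $d_a=1$ and $q=Q=3$, the threefold $X$ is birational to Hirokado's Calabi–Yau threefold [H]. Formula (3) gives $\chi(\mathcal O_X)=0$, as it should.
- Let $q=2$ and $Q=4$, and let each $C_a$ be the elliptic curve $w^3=y^3+1$ with the map $y$. Then $(n_0,n_1,n_2)=(0,1,3)$, and the first and third terms of (3) vanish. So $\chi(\omega_X)=-27$: each of the $27$ triple points contributes $-1$.

For integers $b,b'$ prime to $p$, define the Dedekind sum
$$s(b,b')=\sum_{j=1}^{q-1}\Big(\Big\{\frac{jb}q\Big\}-\frac12\Big)\Big(\Big\{\frac{jb'}q\Big\}-\frac12\Big).$$

**Proposition 3.2.** *As $Q\to\infty$ with the other data fixed, $\chi(\omega_X)=-\gamma\,d\,Q^3+O(Q^2)$, where*
$$\gamma=\frac{(q-1)(q+2)}{24q}-\frac12\sum_{a<c}s(b_a,b_c).$$

*Proof.* The set $Z_a$ has $d_aQ-O(1)$ points, and all but $O(1)$ of them are unramified. By (F1),
$$\chi_{a,j}=-d_aQ\{jb_a/q\}+O(1).$$
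We compute the coefficient of $d\,Q^3$ in each term of (3).

The first term gives $-\sum\prod_a\{j_ab_a/q\}$. The sum is over the $(q-1)(q-2)$ triples of nonzero residues with sum zero. Write each factor as $\frac12+(\{\cdot\}-\frac12)$ and expand. The terms of odd degree cancel under $j_a\mapsto-j_a$.

For a quadratic term, the sum over all pairs of nonzero residues $(j_a,j_c)$ is zero. Removing the pairs with $j_a+j_c\equiv0$ leaves $s(b_a,b_c)$. So the first term gives
$$-\frac{(q-1)(q-2)}8-\frac12\sum_{a<c}s(b_a,b_c).$$

Put $\sigma_r=\sum_i(i/q)^r$, so that
$$\sigma_1=\frac{q-1}2,\qquad \sigma_2=\frac{(q-1)(2q-1)}{6q},\qquad \sigma_3=\frac{(q-1)^2}{4q}.$$
The second term gives $\frac16\sum_{i,j}\big(\frac{i+j}q\big)^3=\frac{q\sigma_3}3+\sigma_1\sigma_2$.

In the third term, each $a$ gives
$$-\sum_{i,j}\int_0^{i/q}x\Big(\frac iq+\frac jq-\Big\{\frac{jb_a}q\Big\}-x\Big)\,dx=-\frac{q\sigma_3}6,$$
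because $\sum_j\{jb_a/q\}=\sum_jj/q$.

The second and third terms together therefore give
$$\sigma_1\sigma_2-\frac{q\sigma_3}6=\frac{(q-1)^2(3q-2)}{24q}.$$
Adding the first term gives $\gamma$. Now use (2). ∎

We have $s(b,b)=\frac{(q-1)(q-2)}{12q}$ and $s(b,-b')=-s(b,b')$. For odd $q$ we have $s(1,2)=\frac{(q-1)(q-5)}{24q}$. For $q=8$ we have $s(1,3)=\frac1{16}$. These give three cases with $\gamma>0$:

| $q$ | $(b_1,b_2,b_3)$ | $\gamma$ |
|---|---|---|
| any $p$ | $(1,1,-1)$ | $(p-1)/12$ |
| $p$ odd | $(2,2,-1)$ | $(p-1)^2/(24p)$ |
| $8$ | $(1,1,3)$ | $1/12$ |

**Proof of Theorem B.** Every smooth projective curve over an algebraically closed field has a tamely ramified map to $\mathbb P^1$. This is classical for odd $p$, and is proved in [SY] for $p=2$. After a Möbius transformation, the map is unramified over $\infty$. Use the first row of the table and let $Q\to\infty$. ∎

## 4. Minimal examples: proof of Theorem A

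Use the second row of the table if $p$ is odd, and the third if $p=2$. In both cases $q\ge3$.

### The curve

**Lemma 4.1.** *There is an ordinary curve $C$ of genus $q$ with a separable map to $\mathbb P^1$ whose ramification indices are all $1$ or $q+1$.*

*Proof.* Let $C_\theta\subset\mathbb P^1\times\mathbb P^1$ be the curve
$$y(y-1)=w^{q+1}(y-\theta).$$
It has bidegree $(2,q+1)$, hence arithmetic genus $q$. For $\theta\neq0,1$ it is integral. Its normalization is then a cyclic cover of the $y$-line of degree $q+1$, totally ramified over $0,1,\theta,\infty$ and unramified elsewhere. This cover has genus $q$, so $C_\theta$ is smooth.

The curve $C_0$ consists of two smooth rational curves meeting transversally in $q+1$ points. Thus $H^1(\mathcal O_{C_0})$ is the first cohomology of its dual graph with coefficients in $k$, and Frobenius acts bijectively on it. This is an open condition on $\theta$, so a general $C_\theta$ is ordinary. ∎

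Take $C_1=C_2=C_3=C$, and move the branch points away from $\infty$. By (F1), every singularity in Lemma 2.1(i) now has type $\frac1p(1,1,-2)$ if $p$ is odd, and type $\frac18(1,1,3)$ if $p=2$.

### The resolution

Define $Y'\to Y$ by the following operations.

- Blow up the reduced curves over (ii). Call the exceptional divisor $G$.
- Blow up the points over (iii). Call the exceptional divisor $G'$.
- If $p=2$, make the weighted blow-up with weights $\frac18(1,1,3)$ at the points over (i). Call the exceptional divisor $G''$. If $p$ is odd, put $G''=0$.

The toric discrepancies are $\frac2q-1$, $\frac3q-1$ and $-\frac38$, respectively. Hence
$$qK_{Y'}\equiv qK_Y-D,\qquad D=(q-2)G+(q-3)G'+3G''. \tag{7}$$
Every prime divisor has coefficient between $0$ and $q-2$ in $D$.

If $p$ is odd, the only singularities of $Y'$ are the points of type $\frac1p(1,1,-2)$.

If $p=2$, subdividing the positive octant at $\tau=\frac18(1,1,3)$ gives two smooth cones and the cone spanned by $e_1,e_2,\tau$. This last cone has index $3$ and contains the lattice point $\frac13(e_1+e_2+\tau)=3\tau-e_3$. So the only singularities of $Y'$ are quotient singularities $\frac13(1,1,1)$.

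In both cases $Y'$ has only isolated Gorenstein toric singularities. In dimension three these have projective crepant toric resolutions: take a regular triangulation of the height-one triangle using all its lattice points. Let $X\to Y'$ be the resulting resolution. Equation (2) applies to this $X$. We now show that $K_{Y'}$, and hence $K_X$, is nef and big for large $Q$.

### The canonical class

Write $S=\sum S_a$ and $Z=\sum Z_a$. By (F1), $\sum_j\deg N_{a,j}=-\frac{q-1}2\deg Z_a$. Since $m$ is prime to $q$,
$$\sum_in_i=\frac{(q-1)(m-1)}2,\qquad \sum_{i,j}n_{i+j}=\frac{q(q-1)(2m-1)}2.$$
So (4), (5) and (6) give
$$c_1(\mathcal A_W)\equiv\frac{q(q-1)}2\big(-Z+(2m-1)E+(m-1)F\big).$$

Duality gives $\pi_*\omega_Y=\mathcal A_W^\vee\otimes\omega_W$. On the other hand, $c_1(\pi_*\omega_Y)=c_1(\mathcal A_W)+\pi_*K_Y$. Therefore
$$\pi_*K_Y=q^2K_W-2c_1(\mathcal A_W).$$
Since $\pi$ is a homeomorphism of degree $q^2$, the operator $\pi^*\pi_*$ is multiplication by $q^2$ on Weil divisors. We also have $K_W=K_P+2E+F$, and $Z\sim(m-1)S-K_P$ by (F2). Combining these,
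$$qK_Y\equiv K_P+(q-1)(m-1)H+(q+1)E+qF,\qquad H:=S-2E-F. \tag{8}$$

The charts in Lemma 2.1 show that the pullbacks of $S_1,S_2,S_3$ to $W$ are locally totally ordered as divisors. Hence
$$h=(1:z_1:z_2:z_3):W\to\mathbb P^3$$
is a morphism, and $h^*\mathcal O(1)$ is the class of $\max(S_1,S_2,S_3)=H$. Likewise $(1:z_a:z_c)$ is a morphism to $\mathbb P^2$, and the pullback of a line is
$$H_{ac}=S_a+S_c-E-F_{ac}.$$
In particular, $H$ and the $H_{ac}$ are nef.

**Lemma 4.2.** *The divisor $M=(q-2)(Q+1)H-D$ is nef on $Y'$.*

*Proof.* We also write $h$ for the composite $Y'\to\mathbb P^3$. The finite set $\Sigma=\mathbb P^3(\mathbb F_Q)$ is cut out by the forms $X_i^QX_j-X_iX_j^Q$, which have degree $Q+1$. The $m$-th roots of unity are the elements of $\mathbb F_Q^*$, and $z_a=y_a$ when $p=2$. So Lemma 2.1 gives $h(\operatorname{Supp}D)\subset\Sigma$.

Let $R\subset Y'$ be an irreducible curve. Suppose first that $h(R)\not\subset\Sigma$. One of the forms above pulls back to a section $\sigma$ that does not vanish identically on $R$. It vanishes on every component of $D$. So $(q-2)\operatorname{div}\sigma-D$ is an effective divisor in the class of $M$ that does not contain $R$. Thus $M\cdot R\geq0$.

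Now suppose that $h(R)$ is a point $o\in\Sigma$. We must show that $D\cdot R\le0$. This is clear if $R$ is disjoint from $D$. It also holds if $R$ is contracted in $W$, because $-D$ is nef over $Y$. So assume that $R$ meets $D$ and maps to a curve in $W$.

The map $h$ has finite fibres over $\mathbb A^3$, and over the points at infinity with three nonzero coordinates. Hence $o$ is the image of a curve in Lemma 2.1(ii), say $o=(0:\zeta:1:0)$.

The fibre $h^{-1}(o)\subset W$ is defined by the functions $1/z_1$, $z_3/z_1$ and $z_1/z_2-\zeta$. In the charts of Lemma 2.1 they generate the ideal $(x,w-\zeta^{-1})$. So the fibre is, as a scheme, a disjoint union of curves $\Gamma$ of type (ii), and $R\subset G$.

The ideal $(x_1,x_2)$ of $\Gamma$ generates $\mathcal O(-G)$ on the blow-up of the singularity $\frac1q(1,1,0)$. Thus the three functions above generate $\mathcal O(-G)$ on a neighbourhood of $R$. It follows that $-G\cdot R\ge0$, and so $D\cdot R\le0$. ∎

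### End of the proof

We have $S=H+2E+F$ and $\sum_{a<c}H_{ac}=2H+E+F$. Therefore
$$(q+1)E+qF=S+(q-1)\sum_{a<c}H_{ac}-(2q-1)H.$$
Substituting into (7) and (8), and using $Q+1=m+2$, we obtain
$$qK_{Y'}\equiv K_P+S+(q-1)\sum_{a<c}H_{ac}+(m-5q+6)H+M .$$
For $m\ge5q-6$, every summand is nef. The first is also big, since $C$ has genus at least $2$. So $K_X$ is nef and big.

The morphism $X\to P=C^3$ is generically finite, so $X$ has maximal Albanese dimension. The inclusions $k(P)\subset L\subset k(P)^{1/q}$ give dominant rational maps $P'\dashrightarrow X\to P$, where $P'$ is a Frobenius twist of $P$. They induce surjections
$$\operatorname{Alb}(P')\to\operatorname{Alb}(X)\to\operatorname{Alb}(P).$$
The outer terms have the same dimension. So $\operatorname{Alb}(X)$ is isogenous to $\operatorname{Jac}(C)^3$, and is therefore ordinary.

Finally, $\chi(\omega_X)\to-\infty$ as $Q\to\infty$, by Proposition 3.2. This proves Theorem A. ∎

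## 5. Finite separable examples: proof of Theorem C

**Lemma 5.1.** *For every $n\ge1$ there is a smooth family $f:\mathcal C\to B$ of connected curves of genus at least $2$, with $\mathcal C$ and $B$ smooth, connected and projective and $\dim\mathcal C=n$, such that:*

- *there is a finite separable morphism $B\to T^{n-1}$;*
- *there is a morphism $\mathcal C\to T$ that is finite and separable on every fibre of $f$;*
- *the relative canonical class satisfies $K_f^n>0$.*

*Proof.* We iterate the Kodaira–Parshin construction. For $n=1$, take $\mathcal C=T$.

Given $f$, with fibres of genus $g$, view $V=\mathcal C\times_B\mathcal C$ as a family over $\mathcal C$ by the second projection. The diagonal $\Delta$ is a section. Fix a prime $\ell\neq p$. Embed $V$ in its relative Jacobian using $\Delta$, and pull back multiplication by $\ell$. This gives a finite étale cover $V'\to V$ such that $V'\to\mathcal C$ has connected fibres and a section. The preimage $\Delta'$ of $\Delta$ is étale over $\mathcal C$ of degree $\ell^{2g}$.

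The $\ell$-th roots of $\mathcal O(\Delta')$ in $\operatorname{Pic}_{V'/\mathcal C}$ form a finite étale cover of $\mathcal C$. Over a connected component of this cover, $\mathcal O(\Delta')$ is an $\ell$-th power up to a line bundle from the base. That line bundle becomes an $\ell$-th power on a smooth Bloch–Gieseker cover [BG], which is finite and, since $\ell\ne p$, separable.

So there is a finite separable morphism $B'\to\mathcal C$, with $B'$ smooth and connected, over which $\mathcal O(\Delta')$ is an $\ell$-th power. Let $\mathcal C'\to V'\times_{\mathcal C}B'$ be the associated cyclic cover branched along $\Delta'$. The family $f':\mathcal C'\to B'$ is smooth with connected fibres. The first two properties hold for the maps
$$B'\to\mathcal C\to T\times B\to T^n,\qquad \mathcal C'\to V\xrightarrow{\ \mathrm{pr}_1\ }\mathcal C\to T .$$

Put $A=\mathrm{pr}_1^*K_f$ and $\delta=1-1/\ell$. Numerically, $K_{f'}$ is the pullback of $A+\delta\Delta$ under the finite surjection $\mathcal C'\to V$. We have $A^{n+1}=0$, $A|_\Delta=K_f$ and $\Delta|_\Delta=-K_f$. Hence
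$$(A+\delta\Delta)^{n+1}=\delta\Delta\cdot\sum_{i=0}^nA^{n-i}(A+\delta\Delta)^i=\delta\sum_{i=0}^n(1-\delta)^iK_f^n>0 .\qquad∎$$

Take such a family with $n=4$. It is defined over some finite field $\mathbb F_Q$. Let $\Phi:B\to B$ be the $k$-linear $Q$-Frobenius, and put
$$X_e=\mathcal C\times_{B,\Phi^e}B .$$
This is a smooth connected projective fourfold. The map $X_e\to T\times B$ is finite, and it is separable on every fibre over $B$. So $X_e\to T^4$ is finite and separable.

The coefficient of $x^4$ in the Todd series $x/(1-e^{-x})$ is $-1/720$. By Grothendieck–Riemann–Roch,
$$\deg\operatorname{ch}_3(Rf_*\mathcal O_{\mathcal C})=-K_f^4/720 .$$
For complexes defined over $\mathbb F_Q$, pullback by $\Phi$ multiplies $\operatorname{ch}_i$ by $Q^i$. Flat base change and Riemann–Roch on $B$ now give
$$\chi(\omega_{X_e})=\chi(\mathcal O_{X_e})=\chi\big(B,(\Phi^{e})^*Rf_*\mathcal O_{\mathcal C}\big)=-\frac{K_f^4}{720}\,Q^{3e}+O(Q^{2e}).$$
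This is negative for large $e$. For $n>4$, take $X_e\times T^{n-4}$. ∎

## 6. Sharpness

The following statement is a consequence of known results. Part (b) is Miyaoka's argument, in the positive-characteristic form due to Langer.

**Proposition 6.1.** *Let $X$ be smooth and projective of maximal Albanese dimension. Then $\chi(\omega_X)\ge0$ in each of the following cases:*

*(a) $\dim X\le2$;*

*(b) $\dim X=3$, $K_X$ is nef, and the Albanese map is generically unramified.*

*Proof.* (a) The case of curves is clear. A surface of maximal Albanese dimension is not uniruled, and we may assume it is minimal. If $\kappa=2$, apply [GSZ]. If $\kappa=0$, use the classification of surfaces. If $\kappa=1$, the surface is elliptic, so $12\chi(\mathcal O_X)=c_2(X)\geq0$.

(b) Let $S$ be a general very ample surface in $X$, and put $\mathcal V=\Omega_X|_S$. This bundle is generically globally generated and has nef determinant. It suffices to prove $c_2(\mathcal V)\ge0$, since $K_X\cdot c_2(X)\ge0$ then follows by taking limits.

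Let $N$ be an ample class on $S$. By [L], some Frobenius pullback of $\mathcal V$ has strongly semistable Harder–Narasimhan factors, and these satisfy Bogomolov's inequality. Their slopes are nonnegative, by generic global generation. Summing the Bogomolov inequalities and applying the Hodge index theorem gives
$$c_1(\mathcal V)^2-2c_2(\mathcal V)\le\frac{(c_1(\mathcal V)\cdot N)^2}{N^2}.$$
Take $N=c_1(\mathcal V)+\varepsilon A$ with $A$ ample. As $\varepsilon\to0$, the right side tends to $c_1(\mathcal V)^2$. ∎

We do not know whether (GL) holds for threefolds with generically unramified Albanese map that have no smooth minimal model.
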